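\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\II}{\mathcal I}
\newcommand{\TT}{\mathcal T}
\newcommand{\1}{\mathbf 1}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[Crystalline Gibbs states for repulsive gases]
{Crystalline Gibbs states and the optimal uniqueness threshold for repulsive gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study classical particles in $\R^d$, $d\ge1$, with a non-negative, translation invariant pair potential. For every $\sigma\in(0,1/3)$ we construct explicit potentials of this kind, decaying at least as fast as $|x|^{-d-\sigma}$, which break translation invariance at all low temperatures. The Gibbs states can be periodic with any prescribed lattice, or quasiperiodic with icosahedral symmetry. We also show that the symmetry can be broken at activities arbitrarily close to the uniqueness bound $e/C_V(\beta)$ of Michelen and Perkins. Hence the constant $e$ is optimal in every dimension.
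\end{abstract}

\maketitle

\section{Introduction}

A basic task of statistical mechanics is to explain how a translation invariant interaction can produce a crystal. At positive temperature this means exhibiting a Gibbs measure in the continuum which is not translation invariant. This is a longstanding problem; see \cite{Si}, \cite{BL} and the references therein. Crystalline ground states are known for several pair potentials \cite{Th}, \cite{Su}. At positive temperature, periodic states are known for the one-dimensional jellium \cite{Ku}, whose potential is not integrable, and in the van der Waals limit \cite{GP}, where the range is sent to infinity. The closest earlier work is that of Israel \cite{Is}; see also \cite{EM}. His convexity argument shows that some summable pair interactions produce long range order, but it neither identifies them nor gives a rate of decay. The recent results \cite{HJLP}, \cite{OA} on continuum phase transitions concern a jump of the density or of the energy, rather than a broken symmetry.

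A second question concerns repulsive potentials, that is, potentials $V\ge0$. Let $z$ be the activity and $C_V(\beta)=\int(1-e^{-\beta V})$. The cluster expansion gives uniqueness of the Gibbs measure for $zC_V(\beta)<1/e$ \cite{Ru1}, and Michelen and Perkins \cite{MP1} raised the constant to $e$. Later improvements \cite{MP2}, \cite{GJ} depend on the shape of the potential. To our knowledge it has remained open whether the constant $e$ itself can be raised. Hard spheres do have a phase transition in the hyperbolic plane \cite{BMP}. In $\R^d$, however, we have found no example in the literature of a single species with a repulsive pair potential and several Gibbs measures, at any activity.

In this paper we construct explicit repulsive potentials, tempered with a power law rate, which have crystalline or quasicrystalline Gibbs states, and we prove that $e$ is optimal. For $d\ge2$ our potentials are not rotation invariant. The crystal problem for radial or finite range potentials is therefore not solved here.

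One boundary estimate (Lemma \ref{I1}) parallels the device by which Pulvirenti and Tsagkarogiannis \cite{PT} bound finite volume corrections. Each group of interacting particles is given a root, and it counts as a boundary term only if the root is closer to the boundary than the range of that group. This gives an error of the order of surface over volume. In our regime the cluster expansion does not converge, but positivity of the potential takes its place. We find that the content of a box can be moved rigidly at a surface cost, which we compare with the energy gained by aligning different boxes. The iteration over scales is in the spirit of Dyson \cite{Dy}. Local translations combined with Jensen's inequality are familiar from proofs of the \emph{absence} of crystals \cite{FP}, \cite{Ri}.

The paper is organized as follows. Section \ref{sec:2} contains the model and the results. In Section \ref{sec:3} we bound the cost of moving boxes, state a criterion for long range order and explain how it is proved. The two estimates that it requires are in Sections \ref{sec:4} and \ref{sec:5}. In Section \ref{sec:6} we prove the criterion and construct the states with broken symmetry. Finally, we verify the criterion at low temperatures in Section \ref{sec:7} and near the uniqueness threshold in Section \ref{sec:8}.

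\section{The model and the results}\label{sec:2}

A configuration is a locally finite set $\omega\subset\R^d$. We write $\omega_A:=\omega\cap A$, we let $N_A$ be the number of its points, and $|A|$ is the volume of $A$. A \emph{repulsive} pair potential is an even measurable function $V:\R^d\to[0,\infty]$; no monotonicity is required. We always assume that
\[
C_V(\beta):=\int_{\R^d}\big(1-e^{-\beta V(x)}\big)\,dx<\infty .
\]
For a bounded region $\La$, let $H^V_\La(\omega)$ be the sum of $V(x-y)$ over the pairs $\{x,y\}\subset\omega$ which meet $\La$. Let $\lambda^z_\La:=\sum_{N\ge0}\frac{z^N}{N!}dq_1\cdots dq_N$, viewed as a measure on the configurations in $\La$. The partition function with boundary condition $\omega$ is
\be
\Xi_\La(\omega):=\int e^{-\beta H^V_\La(\xi\cup\,\omega_{\La^c})}\,\lambda^z_\La(d\xi)\in[1,e^{z|\La|}].
\ee
A probability $\nu$ is a \emph{Gibbs measure} if, for every bounded $\La$, the conditional law of $\omega_\La$ given $\omega_{\La^c}$ is $\Xi_\La^{-1}e^{-\beta H^V_\La}\lambda^z_\La$. Gibbs measures exist, and their $n$-point correlation functions are bounded by $z^n$; see \cite{Ja}. For the hard-core potentials of Theorem \ref{thm1} a translation invariant one exists \cite{Ru2}. We write $\E$ for the expectation under $\nu$, and $\rho$ for the density when $\nu$ is translation invariant.

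\begin{definition}
For a translation invariant $\nu$ and $k\in\R^d\setminus\{0\}$ let
\[
\Psi_k(A):=\sum_{x\in\omega_A}e^{ik\cdot x},\qquad
M_k(\ell):=\ell^{-d}\,\E\big|\Psi_k([0,\ell)^d)\big| .
\]
The triangle inequality gives $M_k(2\ell)\le M_k(\ell)$. We say that $\nu$ has a \emph{Bragg peak} at $k$ if $M_k:=\lim_{p\to\infty}M_k(2^p)>0$.
\end{definition}

We now define the potentials. We fix wave vectors $k_1,\dots,k_D\in\R^d$ with the following property.
\begin{itemize}
\item[(K)] There are $C_K\ge1$ and $\tau\ge0$ such that, for all $\eta\in(0,1]$ and $\theta\in\R^D$, some $t\in\R^d$ with $|t|\le C_K\eta^{-\tau}$ satisfies $|e^{ik_j\cdot t}-e^{i\theta_j}|\le\eta$ for every $j$.
\end{itemize}
This holds with $\tau=0$ for linearly independent vectors, and it forces the vectors $\pm k_j$ to be distinct and non-zero. We also fix $\sigma\in(0,1/3)$ and a function $\chi=\chi_0*\chi_0$, where $\chi_0$ is a smooth radial probability density of compact support which is positive on $[-1,1]^d$. Let $\chi_L:=L^{-d}\chi(\cdot/L)$. Given an integer $n_0$, we set
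\be\label{scales}
L_n:=2^{n^2},\qquad a_n:=\Big(\frac{L_{n_0}}{L_n}\Big)^{\sigma},\qquad J:=\sum_{n\ge n_0}a_n\chi_{L_n},
\ee
\be\label{W}
W(x):=J(x)\sum_{j=1}^D\big(1-\cos(k_j\cdot x)\big).
\ee
The function $W$ is smooth and vanishes at the origin. Summing the series gives
\be\label{decay}
0\le W(x)\le C\gamma^d(1+\gamma|x|)^{-d-\sigma},\qquad \gamma:=1/L_{n_0}.
\ee
Moreover $\int J=\sum_{n\ge n_0}a_n\to1$ as $n_0\to\infty$. Our potentials have the form
\be\label{V}
V=V_0+\alpha W,
\ee
where $\alpha>0$ and $V_0$ is a repulsive potential which vanishes for $|x|\ge r$, for some integer $r$.

\begin{theorem}\label{thm1}
Let $d\ge1$ and $\alpha=1$, and assume that $V_0=\infty$ near the origin. There is $\mu_0>0$ such that for every $\mu\in(0,\mu_0]$ there are $n_*$ and $\beta_0$ with the following property. If $n_0\ge n_*$, $\beta\ge\beta_0$ and $z=e^{\beta\mu}$, then every translation invariant Gibbs measure of $V$ has a Bragg peak at each of $k_1,\dots,k_D$.
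\end{theorem}

\begin{theorem}\label{thm2}
Let $d\ge1$, $k\in\R^d\setminus\{0\}$ and $\epsilon>0$. There are a smooth bounded potential \eqref{V}, with $D=1$ and $k_1=k$, and an activity $z$ with
\[
zC_V(1)<e+\epsilon,
\]
such that at $\beta=1$ every translation invariant Gibbs measure has a Bragg peak at $k$.
\end{theorem}

These theorems are proved in Sections \ref{sec:7} and \ref{sec:8}. The next statement, proved in Section \ref{sec:6}, turns Bragg peaks into broken symmetry.

\begin{prop}\label{broken}
Suppose that a translation invariant Gibbs measure has Bragg peaks at $k_1,\dots,k_D$. Then there is a Gibbs measure, for the same $V,\beta,z$, with one-point correlation function
\be\label{onepoint}
\rho^{(1)}(x)=\rho+\frac1D\sum_{j=1}^DM_{k_j}\cos(k_j\cdot x).
\ee
It is invariant under the translation by $t$ if and only if $k_j\cdot t\in2\pi\Z$ for all $j$.
\end{prop}

\begin{corollary}
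In every dimension, $e$ is the largest constant $c$ such that every repulsive potential has a unique Gibbs measure whenever $zC_V(\beta)<c$.
\end{corollary}

{\it Proof.} Uniqueness for $zC_V(\beta)<e$ is the theorem of \cite{MP1}. If the Gibbs measure in Theorem \ref{thm2} were unique, it would be translation invariant. Proposition \ref{broken} would then give a second one. \qed

\begin{remark}\rm
If $k_1,\dots,k_d$ is a basis of the reciprocal of a given lattice, we obtain a Gibbs measure whose periods are exactly that lattice.

Property (K) also holds for rationally independent vectors with algebraic coordinates. Indeed, Liouville's inequality gives $|\sum_jm_jk_j|\ge c|m|^{-\tau'}$ for $m\in\Z^D\setminus\{0\}$. Consider
\[
f(t):=\prod_j\Big(\frac{1+\cos(k_j\cdot t-\theta_j)}2\Big)^p .
\]
Its constant term is at least $(2p+1)^{-D}$ and the moduli of its coefficients add up to $1$. So its average over $[0,T]^d$ is at least $(2p+1)^{-D}-Cp^{\tau'}/T$. On the other hand $f(t)\le e^{-p\eta^2/4}$ unless $t$ satisfies the inequalities in (K). It suffices to take $p=\lceil C_1\eta^{-3}\rceil$ and $T=C_2p^{\tau'+D}$ with $C_1,C_2$ large.

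An example in $\R^3$ is given by the six vectors $(0,1,\pm\phi)$, $(1,\pm\phi,0)$, $(\pm\phi,0,1)$, where $\phi$ is the golden ratio. Then $W$ has icosahedral symmetry, and hard spheres with this tail have a quasiperiodic Gibbs measure with no period.
\end{remark}

\begin{remark}\rm
In low dimensions a slowly decaying tail cannot be avoided; see \cite{GM} for $d=1$ and \cite{FP}, \cite{Ri} for $d=2$. We do not expect the exponent $1/3$ to be optimal. Our proof uses the gaps between the scales $L_n$ and does not cover a pure power law.
\end{remark}

\section{Finite volume corrections and strategy of the proofs}\label{sec:3}

From now on $\nu$ is a translation invariant Gibbs measure for \eqref{V}, and we write $\Psi_j$, $M_j$ for $\Psi_{k_j}$, $M_{k_j}$. Let $U:=[0,1)^d$. We denote by $\Xi^0_\La(z)$ the partition function of $V_0$ alone, with no particles outside $\La$, and we set
\be
s:=\log\Xi^0_U(z),\qquad e_W:=\frac12\,\E\sum_{x\in\omega_U}\sum_{y\in\omega}W(x-y).
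\ee
Both theorems will follow from one criterion.

\begin{prop}\label{crit}
Given $\kappa,c_0>0$, there is $n_*$, depending only on $\kappa$, $c_0$, $\alpha$, $r$, $d$, $\sigma$, $\chi$ and the $k_j$, with the following property. If $n_0\ge n_*$,
\be\label{apriori}
(\E N_U^4)^{1/4}\le\kappa,\qquad (1+s)/\beta\le\kappa,
\ee
and
\be\label{low}
\rho^2-2e_W\ge c_0,
\ee
then $\nu$ has a Bragg peak at each $k_j$.
\end{prop}

In Sections \ref{sec:3}--\ref{sec:6} we assume \eqref{apriori}. The constants $C$ may depend on the parameters listed in Proposition \ref{crit}, but not on $n_0,n,\beta,z,\nu$ or the volume. By \eqref{apriori} and the Cauchy--Schwarz inequality,
\be\label{second}
\E[N_AN_{A'}]\le\kappa^2|A|\,|A'|
\ee
whenever $A$ and $A'$ are unions of cubes of the unit grid.

\subsection{The cost of moving boxes}

We fix $n\ge n_0$ and put
\be\label{param}
h=h_n:=L_n\,2^{-\lceil(1-\sigma)n\rceil},\qquad \eta:=2^{-n},\qquad T:=\lceil C_K(\eta/2)^{-\tau}\rceil .
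\ee
Thus $h$ is a power of $2$ with $L_{n-1}\le h\le L_n$. We take $n_0$ so large that $2(T+r)<h$ for all $n\ge n_0$. Applying (K) to an $\eta/2$-net of the $D$-dimensional torus, we get a set $\TT$ of at most $(C/\eta)^D$ vectors of length at most $T$, which realize any choice of the $D$ phases up to an error $\eta$.

Let $\La=[0,2^p)^d$ with $p$ large, and divide it into boxes $B$ of side $h$ and centres $c_B$. In each box let $t_B$ be the first element of $\TT$ such that
\be\label{align}
\Big|e^{ik_j\cdot t_B}\Psi_j(B)-|\Psi_j(B)|\Big|\le\eta\,|\Psi_j(B)|,\qquad j=1,\dots,D.
\ee
Let $B^\circ$ be the concentric cube of side $h-2(T+r)$ and let $\Gamma:=\La\setminus\bigcup_BB^\circ$. We erase the particles in $\Gamma$ and translate the remaining ones:
\be
\omega':=\omega_{\La^c}\cup\bigcup_B\big(\omega_{B^\circ}+t_B\big).
\ee
A translated particle stays in its box, at distance at least $r$ from the complement of that box.

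\begin{lemma}\label{move}
We have
\[
\frac1{|\La|}\,\E\big[H^W_\La(\omega)-H^W_\La(\omega')\big]\le C\,\frac{T+n}h .
\]
\end{lemma}

{\it Proof.} In $\omega'$ the potential $V_0$ couples a translated particle only to particles of the same box, and their relative positions are unchanged. Since $V_0\ge0$,
\[
H^{V_0}_\La(\omega)\ge H^{V_0}_\Gamma(\omega_\Gamma)+H^{V_0}_\La(\omega').
\]
The Gibbs property therefore gives
\[
\E\Big[e^{\beta\alpha(H^W_\La(\omega)-H^W_\La(\omega'))}\,\Big|\,\omega_{\La^c}\Big]
\le\frac1{\Xi_\La(\omega)}\int e^{-\beta H^{V_0}_\Gamma(\omega_\Gamma)}\,e^{-\beta H^V_\La(\omega')}\,\lambda^z_\La(d\omega_\La).
\]
We bound the last exponential by its sum over all $|\TT|^{|\La|/h^d}$ possible choices of the vectors $t_B$, where $|\TT|$ is the cardinality of $\TT$. For a fixed choice the integral factorizes.

The integral over $\omega_\Gamma$ is $\Xi^0_\Gamma(z)$. It is at most $e^{s|\Gamma|}$, because $\Gamma$ is a union of unit cubes and $V_0\ge0$. After a change of variables, the other factor is the integral of $e^{-\beta H^V_\La}$ over the configurations in $\bigcup_B(B^\circ+t_B)\subset\La$. It is therefore at most $\Xi_\La(\omega)$.

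Both energies are integrable by \eqref{decay} and \eqref{second}, so Jensen's inequality gives
\[
\beta\alpha\,\E\big[H^W_\La(\omega)-H^W_\La(\omega')\big]\le s|\Gamma|+\frac{|\La|}{h^d}\log|\TT| .
\]
We conclude by $|\Gamma|\le2d(T+r)|\La|/h$, $\log|\TT|\le Cn$ and \eqref{apriori}. \qed

\subsection{Strategy of the proof of Proposition \ref{crit}}

We split the energy according to the range. Let $W_m(x):=\chi_{L_m}(x)\sum_j(1-\cos(k_j\cdot x))$ and
\[
\Delta_m:=\frac1{|\La|}\,\E\Big[\sum_{x,y\in\omega_\La}W_m(x-y)-\sum_{x,y\in\omega'_\La}W_m(x-y)\Big].
\]
The quantities to be estimated are
\be
\II_1:=\sum_{n_0\le m<n}a_m\Delta_m,\qquad \II_2:=\sum_{m\ge n}a_m\Delta_m .
\ee
By \eqref{decay} and \eqref{second}, the pairs with one particle outside $\La$ contribute $o(|\La|)$ to both expected energies in Lemma \ref{move}. Hence, as $p\to\infty$ with $n$ and $n_0$ fixed,
\be\label{sum}
\II_1+\II_2\le C\,\frac{T+n}h+o(1).
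\ee

The term $\II_1$ collects the interactions shorter than a box. The move can increase them, but only by a finite volume correction. The term $\II_2$ collects the interactions longer than a box. Up to a small error the move decreases them, and the gain measures the order that is lost between the scales $h_n$ and $L_{n+1}$. Inequality \eqref{sum} will show that these losses have a small sum over $n$. Condition \eqref{low} provides order at the first scale.

\section{Boundary contributions of rooted pairs}\label{sec:4}

\begin{lemma}\label{I1}
We have $\II_1\ge-C\,(a_{n-1}L_{n-1}+T^{d+1})/h$.
\end{lemma}

{\it Proof.} Let $\chi$ be supported in the ball of radius $b\ge1$, and let $R_m:=bL_m+2T$. We regard the first particle $x$ of an ordered pair as its root, and we follow each particle from $\omega$ to $\omega'$. As in \cite{PT}, for a root $x\in\omega_B$ we insert
\[
1=\1_{\{d(x,B^c)>R_m\}}+\1_{\{d(x,B^c)\le R_m\}} .
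\]
A pair which interacts through $W_m$, before or after the move, has length at most $R_m$ in $\omega$.

If the root is of the first type, all its partners lie in $B$. Such a pair either keeps its relative position or loses a particle. Since $W_m\ge0$, these roots give a non-negative contribution to $\Delta_m$.

For the roots of the second type we drop the energy before the move. After the move each pair contributes at most $CL_m^{-d}$. In each box these roots lie in at most $CR_mh^{d-1}$ unit cubes, and for each such cube the partners lie in at most $CR_m^d$ unit cubes. By \eqref{second},
\[
\Delta_m\ge-C\,\frac{R_m^{d+1}}{L_m^d\,h}\ge-C\,\frac{L_m+T^{d+1}}h .
\]
It remains to use $\sum_{m\ge n_0}a_m\le C$ and $\sum_{m<n}a_mL_m\le Ca_{n-1}L_{n-1}$. \qed

\section{Estimate for $\II_2$}\label{sec:5}

\begin{lemma}\label{I2}
For every $j$, and $2^p\ge L_{n+1}$,
\[
\II_2\ge C^{-1}a_{n+1}\big(M_j(h)-M_j(L_{n+1})\big)^2-Ca_n\Big(\eta^2+\frac h{L_n}\Big).
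\]
\end{lemma}

{\it Proof.} Let $m\ge n$ and $L=L_m$, so that $L\ge h$. For $x\in B$ and $y\in B'$,
\be\label{freeze}
|\chi_L(x-y)-\chi_L(c_B-c_{B'})|\le C\,\frac hL\,L^{-d}\,\1_{\{|c_B-c_{B'}|\le CL\}} .
\ee
For each $B$ the indicator selects at most $C(L/h)^d$ boxes $B'$. The particles remain in their boxes, so by \eqref{second} we may replace $\chi_L(x-y)$ by $\chi_L(c_B-c_{B'})$ in both sums defining $\Delta_m$, with an error at most $Ch/L$.

Before the move,
\[
\sum_{x\in\omega_B}\sum_{y\in\omega_{B'}}\big(1-\cos(k_j\cdot(x-y))\big)=N_BN_{B'}-\mathrm{Re}\,\Psi_j(B)\overline{\Psi_j(B')} .
\]
The terms of this sum are non-negative. Hence the same sum after the move can only increase if we restore the erased particles, translated with their boxes. Two unit complex numbers $u,u'$ within distance $\eta$ of $1$ satisfy $\mathrm{Re}\,u\overline{u'}\ge1-2\eta^2$. By \eqref{align}, the sum after the move is therefore at most
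\[
N_BN_{B'}-(1-2\eta^2)\,|\Psi_j(B)|\,|\Psi_j(B')| .
\]
Let
\[
G_j(B,B'):=|\Psi_j(B)|\,|\Psi_j(B')|-\mathrm{Re}\,\Psi_j(B)\overline{\Psi_j(B')}\ge0 .
\]
Using \eqref{second} once more for the term with $\eta^2$, we obtain
\be\label{gain}
\Delta_m\ge\frac1{|\La|}\sum_{j=1}^D\sum_{B,B'}\chi_L(c_B-c_{B'})\,\E\,G_j(B,B')-C\Big(\eta^2+\frac hL\Big).
\ee

For $m\ne n+1$ we discard the sum in \eqref{gain}, which is non-negative. For $m=n+1$ we divide $\La$ into cubes $Q$ of side $L$. We keep a single $j$, and only the pairs $B,B'$ lying in the same cube. For these pairs $\chi_L(c_B-c_{B'})\ge C^{-1}L^{-d}$. Moreover,
\[
\sum_{B,B'\subset Q}G_j(B,B')=\Big(\sum_{B\subset Q}|\Psi_j(B)|\Big)^2-|\Psi_j(Q)|^2
\ge\Big(\sum_{B\subset Q}|\Psi_j(B)|-|\Psi_j(Q)|\Big)^2 .
\]
By Jensen's inequality and translation invariance, the last expression has expectation at least $L^{2d}(M_j(h)-M_j(L))^2$. Summing over $Q$ and $m$, with $\sum_{m\ge n}a_m\le Ca_n$, proves the lemma. \qed

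\section{Correlations}\label{sec:6}

{\it Proof of Proposition \ref{crit}.} We insert Lemmas \ref{I1} and \ref{I2} into \eqref{sum} and let $p\to\infty$:
\be\label{step}
a_{n+1}\big(M_j(h_n)-M_j(L_{n+1})\big)^2\le C\Big[\frac{T^{d+1}+n}{h_n}+\frac{a_{n-1}L_{n-1}}{h_n}+a_n\Big(\eta^2+\frac{h_n}{L_n}\Big)\Big].
\ee
By \eqref{scales} and \eqref{param},
\[
\frac{h_n}{L_n}\le2^{-(1-\sigma)n},\qquad
\frac{a_{n-1}L_{n-1}}{h_n}=a_n\Big(\frac{L_{n-1}}{L_n}\Big)^{1-\sigma}\frac{L_n}{h_n}\le4a_n2^{-(1-\sigma)n}.
\]
The first term in the bracket is at most $C2^{Cn-n^2}$. Since $a_n\ge2^{-\sigma n^2}$, this is at most $Ca_n2^{-n}$. Thus the right hand side of \eqref{step} is at most $Ca_n2^{-(1-\sigma)n}$. Now $a_n/a_{n+1}=2^{\sigma(2n+1)}$, so
\[
M_j(h_{n+1})\ge M_j(L_{n+1})\ge M_j(h_n)-C2^{-(1-3\sigma)n/2}.
\]
As $\sigma<1/3$, we can sum over $n\ge n_0$:
\be\label{chain}
M_j\ge M_j(h_{n_0})-C2^{-(1-3\sigma)n_0/2}.
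\ee

We turn to the first scale. Let $h=h_{n_0}$ and $L=L_{n_0}$. Keeping only one term of $W$, we have
\[
2e_W|\La|\ge\E\sum_{x,y\in\omega_\La}\chi_L(x-y)-\E\sum_{x,y\in\omega_\La}\chi_L(x-y)\cos(k_j\cdot(x-y)).
\]
Since $\chi$ is a convolution square, Jensen's inequality bounds the first expectation from below by
\[
\rho^2\int_\La\int_\La\chi_L(x-y)\,dx\,dy=\rho^2|\La|(1-o(1)).
\]
In the second we use \eqref{freeze}, the bound $\E|\Psi_j(B)\Psi_j(B')|\le\E|\Psi_j(B)|^2$, and $\sum_{B'}h^d\chi_L(c_B-c_{B'})\le1+Ch/L$. We find
\[
\rho^2-2e_W\le h^{-2d}\,\E|\Psi_j(B)|^2+C\,\frac hL\le\kappa^{4/3}M_j(h)^{2/3}+C\,\frac hL .
\]
The last step is H\"older's inequality, with $\E|\Psi_j(B)|^4\le\kappa^4h^{4d}$. For large $n_0$, condition \eqref{low} now gives $M_j(h_{n_0})\ge\kappa^{-2}(c_0/2)^{3/2}$. Together with \eqref{chain}, this shows that $M_j>0$ if $n_0$ is large enough. \qed

\medskip

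{\it Proof of Proposition \ref{broken}.} Fix $k=k_j$ and let $\psi_\ell:=\ell^{-d}\Psi_k([0,\ell)^d)$ for integer $\ell$. This is an average of $\psi_1$ under the unitary operators $f(\omega)\mapsto e^{ik\cdot y}f(\omega-y)$, $y\in\Z^d$. By the mean ergodic theorem $\psi_\ell$ converges in $L^2(\nu)$ to some $\psi$, and $\E|\psi|=M_k$.

Removing a bounded set from the cube, or translating the cube by a fixed vector, changes $\psi_\ell$ by $O(1/\ell)$ in $L^2(\nu)$. Hence, up to null sets, $\psi$ is a function of $\omega_{\La^c}$ for every bounded $\La$, and $\psi(\omega+t)=e^{ik\cdot t}\psi(\omega)$ for every $t$. Let $u_j:=\overline\psi/|\psi|$, with $u_j:=0$ where $\psi=0$. Then $u_j(\omega+t)=e^{-ik\cdot t}u_j(\omega)$, and so $\E u_j=0$. It follows that
\[
\nu':=\Big(1+\frac1D\sum_j\mathrm{Re}\,u_j\Big)\nu
\]
is a probability. Its density with respect to $\nu$ does not depend on the configuration in any bounded region, so $\nu'$ is a Gibbs measure.

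The complex measure $A\mapsto\E[u_jN_A]$ is multiplied by $e^{-ik\cdot t}$ when $A$ is translated by $t$. Thus it equals $b_je^{-ik\cdot x}dx$ for a constant $b_j$, and $b_j=\E[u_j\psi_\ell]$ for every $\ell$. Letting $\ell\to\infty$ gives $b_j=M_k$, which proves \eqref{onepoint}.

If $k_j\cdot t\in2\pi\Z$ for all $j$, the translation by $t$ preserves the $u_j$ and hence $\nu'$. Otherwise it changes \eqref{onepoint}. \qed

\section{Low temperatures}\label{sec:7}

To verify \eqref{low} we compare two bounds on the pressure. Along the cubes $\La=[0,2^p)^d$ we define
\[
P:=\liminf\frac1{|\La|}\,\E\log\Xi_\La(\omega),\qquad
p_0(z'):=\limsup\frac1{|\La|}\log\Xi^0_\La(z')\le z'.
\]

\begin{lemma}\label{upper}
For every $z'>0$ we have $P\le p_0(z')+\rho\log(z/z')-\beta\alpha e_W$.
\end{lemma}

{\it Proof.} By the Gibbs property and $V_0\ge0$,
\[
\Xi_\La(\omega)\,\E\Big[(z'/z)^{N_\La}e^{\beta\alpha H^W_\La}\,\Big|\,\omega_{\La^c}\Big]\le\Xi^0_\La(z').
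\]
We take logarithms and expectations, apply Jensen's inequality, and use $\E H^W_\La\ge e_W|\La|$. \qed

\medskip

{\it Proof of Theorem \ref{thm1}.} The hard core gives $N_U\le N_0$ for a constant $N_0$, and $s\le1+\beta\mu N_0$. So \eqref{apriori} holds for all $\beta\ge1$, with $\kappa$ independent of $\beta$ and $n_0$.

Let $\eta_0:=1/(32D)$, $T_0:=C_K\eta_0^{-\tau}$ and $\mu_0:=\eta_0(2T_0+r+2)^{-d}$. For $\mu\le\mu_0$ define $\rho_1$ and $\ell$ by
\[
\mu=\eta_0\rho_1,\qquad \rho_1=\ell^{-d}.
\]
By (K), within distance $T_0$ of each point of $\ell\Z^d$ there is a point $x$ with $|e^{ik_j\cdot x}-1|\le\eta_0$ for all $j$. Around each of these we take a ball of radius $\min\{1,\eta_0/\max_j|k_j|\}$, and we call its volume $v$. The balls are at mutual distance at least $r$.We keep the balls at distance at least $r$ from $\La^c$; their number is $N=(\rho_1+o(1))|\La|$. We restrict $\Xi_\La(\omega)$ to the configurations with one particle in each of these balls and no others. These configurations have $\lambda^z_\La$-measure $(zv)^N$, and $V_0$ does not contribute to their energy. Their interaction with $\omega_{\La^c}$ has expectation $o(|\La|)$.

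Any two particles $x,x'$ of such a configuration satisfy $1-\cos(k_j\cdot(x-x'))\le8\eta_0^2$. For large $n_0$ we also have $\sum_{x'}J(x-x')\le2\rho_1$, by comparing each sum of $\chi_{L_n}$ with its integral. So the energy inside $\La$ is at most $8D\eta_0^2\rho_1N=\mu N/4$. Therefore
\[
P\ge\rho_1\Big(\frac34\beta\mu+\log v\Big).
\]
Lemma \ref{upper} with $z'=1$ gives $P\le1+\beta(\mu\rho-e_W)$. Hence there is $\beta_0\ge1$, independent of $n_0$, such that for $\beta\ge\beta_0$
\[
\mu\rho-e_W\ge\tfrac12\mu\rho_1 .
\]
This implies first $\rho\ge\rho_1/2$, and then $e_W\le\mu\rho\le2\eta_0\rho^2$. Thus $\rho^2-2e_W\ge\rho_1^2/8$, and Proposition \ref{crit} applies. \qed

\section{The activity threshold}\label{sec:8}

In this section $\beta=1$. We first show that, below the threshold, the pressure of a weak potential is at most its homogeneous mean field value, up to a small error. The proof uses a variant of the recursion of \cite{MP1}.

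\begin{lemma}\label{weak}
Let $c,\rho_0,g>0$ with $c\rho_0<1$, and let $z':=\rho_0e^{c\rho_0}$. There is $\epsilon_0>0$ such that every finite range potential with $0\le V_0\le\epsilon_0$ and $\int V_0=c$ satisfies
\[
p_0(z')\le\rho_0+\frac c2\rho_0^2+g .
\]
\end{lemma}

{\it Proof.} Let $\zeta\ge0$ be a bounded activity profile of bounded support. We write $\Xi^0(\zeta)$ and $\rho_\zeta$ for the partition function and the one-point function of $V_0$ with this activity. Let $\zeta_{x,t}:=\zeta e^{-tV_0(x-\cdot)}$. Differentiating $\log\Xi^0(\zeta_{x,t})$ in $t$ gives
\be\label{rec}
\rho_\zeta(x)=\zeta(x)\frac{\Xi^0(\zeta_{x,1})}{\Xi^0(\zeta)}
=\zeta(x)\exp\Big\{-\int_0^1dt\int V_0(x-y)\,\rho_{\zeta_{x,t}}(y)\,dy\Big\}.
\ee
Fix $w\in(0,z']$ and an integer $n$, and define
\[
b_0^-:=0,\qquad b_0^+:=w,\qquad b_{i+1}^+:=we^{-cb_i^-},\qquad b_{i+1}^-:=we^{-n\epsilon_0-cb_i^+}.
\]
Induction on $i\le n$ in \eqref{rec} shows the following. If $\zeta\le w$ everywhere and $\zeta\ge we^{-(n-i)\epsilon_0}$ on the ball of radius $ir$ around $x$, then $b_i^-\le\rho_\zeta(x)\le b_i^+$.

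We apply this to $\zeta=w\1_\La$, at the points farther than $nr$ from $\La^c$. At the other points we use $\rho_\zeta\le w$. Since $w\,\partial_w\log\Xi^0_\La(w)=\int_\La\rho_\zeta$, we get
\[
p_0(z')\le\int_0^{z'}b_n^+\,\frac{dw}w ,
\]
where $b_n^+\le w$ depends only on $w,n,c$ and $\epsilon_0$.

As $\epsilon_0\to0$, $b_n^+$ tends to the $n$-th iterate of $F(b):=we^{-cb}$, started at $0$ or at $w$. Since $cz'<e$,
\[
0\le(F\circ F)'=cw\,(cF)e^{-cF}\le cw/e<1 .
\]
So the iterates converge to the solution $b(w)$ of $w=be^{cb}$. Finally,
\[
\int_0^{z'}b(w)\,\frac{dw}w=\int_0^{\rho_0}(1+cb)\,db=\rho_0+\frac c2\rho_0^2 .
\]
By dominated convergence, it suffices to choose $n$ large and then $\epsilon_0$ small. \qed

\medskip

{\it Proof of Theorem \ref{thm2}.} For a small $\delta>0$ we set
\[
\alpha:=\delta,\qquad c:=1-\delta,\qquad \rho_0:=\frac1{1-3\delta/4},\qquad z:=\rho_0e^{\rho_0}.
\]
We fix $\delta$ so that $z<e+\epsilon$. Note that $c\rho_0<1$. Let $V_0\ge0$ be an even smooth function with $\int V_0=c$, compactly supported in
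\[
\{x:\ \cos(k\cdot x)<-1+\delta/8\}.
\]
This open set has infinite volume, so $\sup V_0$ can be taken as small as we wish. We choose it below.

Write $\widehat V(q):=\int V(x)\cos(q\cdot x)\,dx$. As $n_0\to\infty$ we have $\widehat J(0)\to1$ and $\widehat J(q)\to0$ for $q\ne0$. Hence $\widehat W(0)\to1$ and $\widehat W(k)\to-1/2$. This gives $\widehat V(0)\to1$ and
\be\label{unstable}
\liminf_{n_0\to\infty}\big(-\rho_0\widehat V(k)\big)\ge\rho_0\Big[(1-\delta)\Big(1-\frac\delta8\Big)+\frac\delta2\Big]\ge1+\frac\delta8 .
\ee
In particular $zC_V(1)\le z\widehat V(0)<e+\epsilon$ for large $n_0$.

For a lower bound on $P$, let $u(x):=\rho_0(1+a\cos(k\cdot x))$ with $a\in(0,1/2)$. Jensen's inequality for the Poisson process of intensity $u$ gives
\begin{align*}
\log\Xi_\La(\omega)\ge{}&\int_\La u\Big(1+\log\frac zu\Big)-\frac12\int_\La\int_\La u(x)u(y)V(x-y)\,dx\,dy\\
&-\sum_{y\in\omega_{\La^c}}\int_\La u(x)V(x-y)\,dx .
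\end{align*}
The last term has expectation $o(|\La|)$. The mean of $(1+a\cos\vartheta)\log(1+a\cos\vartheta)$ over a period is $a^2/4+O(a^4)$. Therefore
\[
P\ge\rho_0+\rho_0^2-\frac{\rho_0^2}2\widehat V(0)+\frac{\rho_0a^2}4\big(-\rho_0\widehat V(k)-1\big)-O(a^4).
\]
We fix $a$ small, depending only on $\delta$. By \eqref{unstable} there is $g>0$, depending only on $\delta$, such that for all large $n_0$
\be\label{lower}
P\ge\rho_0+\tfrac12\rho_0^2+3g .
\ee

We now choose $V_0$ so that Lemma \ref{weak} holds with this $g$. This fixes the range $r$. For $z'=\rho_0e^{c\rho_0}$ we have $\log(z/z')=\delta\rho_0$, so Lemma \ref{upper} gives
\[
P\le\rho_0+\frac{1-\delta}2\rho_0^2+g+\delta\rho\rho_0-\delta e_W .
\]
Comparing with \eqref{lower},
\[
2g\le\delta\Big(\rho\rho_0-\frac{\rho_0^2}2-e_W\Big)\le\frac\delta2\big(\rho^2-2e_W\big).
\]
This is \eqref{low} with $c_0=4g/\delta$. Finally, $s\le z$ and the correlation functions are bounded by powers of $z$, so \eqref{apriori} holds with $\kappa$ depending only on $z$. For $n_0$ large enough, Proposition \ref{crit} concludes the proof. \qed

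\end{document}
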